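\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb,enumerate}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{df}{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Par}{\mathcal{P}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sgn}{\operatorname{sign}}
\newcommand{\av}{\operatorname{Av}}

\title{Ruelle's Probability Cascades and the Ferromagnetic Boundary of Spin Glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We locate the ferromagnetic phase of Ising spin glasses whose gaussian couplings carry a bias $\lambda$. The SK model is shown to be a ferromagnet exactly when $\lambda>\max(1,T)$, zero temperature included, as predicted by Toulouse. Our main result carries this over to the Edwards-Anderson model on $\Z^D$, $D\geq2$, with a positive definite coupling profile of finite range $R$. There is no ferromagnetic order for $\lambda\leq1$, whereas for $\lambda>\max(1,T)$ there is order at every large finite $R$. Below the multicritical point the phase boundary therefore becomes vertical as $R\to\infty$. The proof uses the quasi-stationarity of Ruelle's Probability Cascades to bound all magnetization profiles with a single cascade, and feeds this bound into a contour argument.
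\end{abstract}
\maketitle

\section{Introduction}
An Ising spin glass with bias $\lambda>0$ is a system of spins $\sigma_i=\pm1$ with Gibbs weights $e^{H(\sigma)/T}$, where
\begin{equation}
H(\sigma)=\sum_{i<j}J_{ij}\sigma_i\sigma_j,\qquad J_{ij}=\lambda S_{ij}+\sqrt{S_{ij}}\,g_{ij}.
\label{ham}
\end{equation}
The $g_{ij}$ are independent standard gaussians and $S$ is a symmetric stochastic matrix. The Sherrington-Kirkpatrick (SK) model is the case $S_{ij}=1/N$. In the spread-out Edwards-Anderson model, the sites lie in $\Z^D$ and $S_{ij}$ is of order $R^{-D}$ up to a finite distance $R$. In both, a given coupling is negative with probability close to $1/2$. We ask for which $(\lambda,T)$ the system is nevertheless a ferromagnet.

Let $f(T,h)$ be the free energy of the unbiased SK model in a field $h$. By a theorem of W.-K.~Chen \cite{ChenFerro}, the biased SK model has the free energy
\begin{equation}
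f_*(\lambda,T)=\max_{0\leq m\leq1}\Big\{f(T,\lambda m)-\frac{\lambda m^2}{2}\Big\}.
\label{chen}
\end{equation}
Toulouse \cite{Toulouse} predicted in 1980 that the maximizer $m_*$ is positive exactly when $\lambda>\max(1,T)$. The boundary between the spin glass and the ferromagnet would then be the vertical segment $\lambda=1$, $0\leq T\leq1$. At $T=0$ this is the prediction of \cite{JMR} that maximum likelihood attains the optimal threshold in $\Z_2$ synchronization.

Much less is understood on the lattice. Nishimori's gauge inequality \cite{Nishimori} shows that order at any temperature implies order on the line $T=1/\lambda$. It was conjectured that the boundary below this line is vertical \cite{Nishimori86,Kitatani}. Simulations of nearest-neighbor models find it almost, but not exactly, so \cite{WHP,CPV}. The proofs of order known to us are of two kinds. Peierls arguments such as \cite{HM} need most couplings to be ferromagnetic. Synchronization arguments \cite{AMMSS,Alaoui,GS} rest on the Bayesian structure of the line $T=1/\lambda$. Neither kind reaches low temperatures near $\lambda=1$, where the ordered phase is itself expected to be glassy.

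The purpose of this paper is to determine this boundary for large range. We prove Toulouse's prediction for all $T\geq0$ (Theorem \ref{toulouse}). We then show that, in every dimension $D\geq2$, the spontaneous magnetization $m_R$ of the infinite lattice system satisfies
\begin{equation*}
m_R(\lambda,T)=0\ \text{ for }\lambda\leq1,\qquad \lim_{R\to\infty}m_R(\lambda,T)=m_*(\lambda,T),
\end{equation*}
locally uniformly in $\lambda>0$ and $T\geq0$ (Theorem \ref{main}). The infinite-volume limit is taken first. Thus, for each $\lambda>1$, one finite range suffices for order at all $T\in[0,1]$.

The starting point is the treatment of the Parisi functional by Arguin \cite{Arguin} as a functional on Ruelle's Probability Cascades (RPC). By {\it quasi-stationarity}, the Aizenman-Sims-Starr ($AS^2$) functional \cite{ASS} of an RPC splits into one term per site. This remains true when each site has its own field. A single cascade therefore bounds the free energy of every magnetization profile by that of an ordinary mean-field ferromagnet, whose one-site free energy is the Parisi functional. We show that the latter is strictly concave in $h^2$. The boundary is then found by an instability calculation at the root of the cascade.

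Several ingredients come from earlier work. We use the recent theorems on full replica symmetry breaking of Lopatto \cite{Lopatto} and H.-B.~Chen \cite{ChenHB} (see also \cite{OpenAI}). The sign of the third derivative of the Parisi solution, an analogue of the GHS inequality, is in \cite{Lopatto} for $T>0$. Pei \cite{Pei} has a finer expansion of $f$ at small field and positive temperature, and we claim no novelty for its second-order term. The comparison of spread-out and SK free energies is that of Guerra, Toninelli and Franz \cite{GT,FT}. Contour arguments for Kac ferromagnets go back to \cite{CP,BZ}, and the idea of flipping the disorder together with the spins is borrowed from Ding and Zhuang \cite{DZ}. The main difficulty left is that a spin glass offers no reference configuration with which to compare a contour. We replace it by an estimate on the response of a small cell that holds in any environment (Proposition \ref{response}).

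Section \ref{sec:rpc} recalls the Parisi functional and derives the $AS^2$ bound. Section \ref{sec:line} treats the SK model. The lattice model is defined in Section \ref{sec:model}, the local estimates are proved in Section \ref{sec:local}, and the contours are handled in Section \ref{sec:contours}. We do not treat nearest-neighbor couplings. For $1<\lambda\leq T$ we show only that $m_R\to0$, not that $m_R$ vanishes at finite $R$.

\section{Ruelle's Probability Cascades}
\label{sec:rpc}

\subsection{The Parisi Functional}
For a function $V$ on $\{\pm1\}^N$ and a set $A$ of configurations, put
$$F_T(V;A)=T\log\sum_{\sigma\in A}e^{V(\sigma)/T},\qquad F_0(V;A)=\max_AV.$$
We omit $A$ when it is the whole cube. This quantity is $(N\log2)$-Lipschitz in $T$. In this notation,
$$f(T,h)=\lim_{N\to\infty}\frac1N\E F_T\Big(N^{-1/2}\sum_{i<j}g_{ij}\sigma_i\sigma_j+h\sum_i\sigma_i\Big).$$
The function $f$ is even, convex and $1$-Lipschitz in $h$, and $(\log 2)$-Lipschitz in $T$. The convergence is locally uniform. Formula \eqref{chen} extends to $T=0$ by continuity.

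\begin{df}
Let $\U_T$ be the set of nondecreasing, right-continuous, integrable functions $\gamma\geq0$ on $[0,1)$ with $\gamma\leq1/T$. For $\gamma\in\U_T$, let $u=u_{T,\gamma}$ solve
\begin{equation}
u_s+\tfrac12\big(u_{xx}+\gamma(s)u_x^2\big)=0,\qquad u(1,x)=T\log2\cosh(x/T),
\label{pde}
\end{equation}
with $u(1,x)=|x|$ if $T=0$. The Parisi functional is
$$\Par_{T,h}(\gamma)=u_{T,\gamma}(0,h)-\frac12\int_0^1s\gamma(s)\,ds.$$
\end{df}

We use the following standard properties \cite{ACprop,ACunique,ACground,CHL,JT}. The function $u$ is even and convex in $x$, and $|u_x|\leq1$. Its $x$-derivatives of positive order are continuous and bounded on $[0,t]\times\R$ for $t<1$, and also for $t=1$ if $T>0$. It\^o's formula applies to them along the diffusion
\begin{equation}
dX_s=\gamma(s)u_x(s,X_s)\,ds+dW_s,
\label{sde}
\end{equation}
which is the continuous form of the backward cavity field of \cite{Arguin}. Finally,
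\begin{equation}
u(t,x)=\sup_a\E\Big[u\Big(1,x+W_1-W_t+\int_t^1\gamma a\,ds\Big)-\frac12\int_t^1\gamma a^2ds\Big],
\label{control}
\end{equation}
where $a$ runs over progressively measurable processes with $|a|\leq1$. In particular,
\begin{equation}
|u_{T,\gamma}-u_{T',\gamma'}|\leq\tfrac32\|\gamma-\gamma'\|_{L^1}+|T-T'|\log2.
\label{lip}
\end{equation}

The next statement collects what we need from the literature. We view $\gamma$ as the distribution function of a measure $d\gamma$ on $[0,1)$.
\begin{thm}[The Parisi Minimizer]
Let $T\geq0$ and $h\in\R$.
\begin{enumerate}[(a)]
\item $f(T,h)=\min_{\U_T}\Par_{T,h}$, and the minimizer $\gamma_{T,h}$ is unique \cite{Talagrand,ACunique,ACground,CHL}.
\item For $\gamma=\gamma_{T,h}$ and $X_0=h$, one has $\E u_x(s,X_s)^2=s$ on the support of $d\gamma$ \cite{ACprop,CHL}.
\item If $T>0$, then $\int_0^1s\gamma_{T,h}(s)ds$ is the limiting mean interaction energy per spin \cite{Panchenko}. Hence it is at most $1$, and $\int_0^1\gamma_{T,h}\leq2$.
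\item If $T\geq1$, then $\gamma_{T,0}\equiv1/T$ \cite{ALR}. If $0<T<1$, the support of $d\gamma_{T,0}$ is an interval $[0,q_T]$ with $q_T>0$ \cite{Lopatto}. If $T=0$, it is $[0,1)$ \cite{ChenHB,OpenAI}.
\end{enumerate}
\label{known}
\end{thm}

\subsection{Quasi-Stationarity and the $AS^2$ Bound}
Let $T>0$, $0=q_0<q_1<\dots<q_{k+1}=1$ and $0=x_0<x_1<\dots<x_k<1$. Set $\gamma=x_l/T$ on $[q_l,q_{l+1})$. Let $(v_\alpha)_{\alpha\in\N^k}$ be the normalized weights of the RPC with parameters $x_1,\dots,x_k$. The overlap $q_{\alpha\alpha'}$ equals $q_{l+1}$ when the longest common initial segment of $\alpha$ and $\alpha'$ has length $l$. In particular $q_{\alpha\alpha}=1$. Let $\eta^1,\dots,\eta^N$ and $\zeta$ be independent centered gaussian fields on $\N^k$, with covariances $q_{\alpha\alpha'}$ for each $\eta^i$ and $q_{\alpha\alpha'}^2/2$ for $\zeta$.

Quasi-stationarity says the following \cite{Arguin,BS}. If the points of a Poisson process of the cascade with parameter $x_l$ are multiplied by iid factors $Y$, the result is in law the same process multiplied by $\E[Y^{x_l}]^{1/x_l}$. Applied from the leaves to the root, this reproduces the Cole-Hopf solution of \eqref{pde}. For a product of independent factors, $\E[Y^{x_l}]^{1/x_l}$ is multiplicative, whether or not they have the same law. Hence, for arbitrary fields $h_i$,
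\begin{align}
T\,\E\log\sum_\alpha v_\alpha\prod_{i=1}^N2\cosh\frac{h_i+\eta^i_\alpha}{T}&=\sum_{i=1}^Nu_{T,\gamma}(0,h_i),\label{qs1}\\
T\,\E\log\sum_\alpha v_\alpha e^{\sqrt N\zeta_\alpha/T}&=\frac N2\int_0^1s\gamma(s)\,ds.\label{qs2}
\end{align}

\begin{prop}[$AS^2$ Bound with Inhomogeneous Fields]
Let $S$ be a positive semi-definite $N\times N$ matrix with nonnegative entries and row sums at most $1$. For all $T\geq0$, $\gamma\in\U_T$ and $h_1,\dots,h_N$,
$$\E F_T\Big(\sum_{i<j}\sqrt{S_{ij}}g_{ij}\sigma_i\sigma_j+\sum_ih_i\sigma_i\Big)\leq\sum_i\Par_{T,h_i}(\gamma).$$
\label{ass}
\end{prop}
\begin{proof}
By \eqref{lip}, it is enough to take $T>0$ and a step function $\gamma$ as above. Increase the diagonal of $S$ so that all row sums equal $1$. This preserves semi-definiteness and does not change the left side. Write $\tau_i=\sigma_i\sigma_i'$. After adding an independent centered gaussian constant, the interaction $V(\sigma)$ has covariance $\frac12\tau^{\top}S\tau$.

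Compare the processes $V(\sigma)+\sqrt N\zeta_\alpha$ and $\sum_i\eta^i_\alpha\sigma_i$, with the reference weights $v_\alpha e^{\sum_ih_i\sigma_i/T}$. With $q=q_{\alpha\alpha'}$, the difference of their covariances is
$$\frac12\tau^\top S\tau+\frac N2q^2-q\sum_i\tau_i=\frac12(\tau-q\mathbf 1)^\top S(\tau-q\mathbf 1).$$
It is nonnegative and vanishes on the diagonal. By \eqref{interp}, the first process has the smaller free energy. The claim follows from \eqref{qs1} and \eqref{qs2}.
\end{proof}

\section{The Toulouse Line}
\label{sec:line}

\subsection{Concavity and Continuity}
\begin{prop}[Concavity in $h^2$]
For $T\geq0$ and $\gamma\in\U_T$, the function $y\mapsto u_{T,\gamma}(0,\sqrt y)$ is strictly concave on $[0,\infty)$. So is $y\mapsto f(T,\sqrt y)$.
\label{concave}
\end{prop}
\begin{proof}
Let $\omega=-u_{xxx}$. This function is odd in $x$, and \eqref{pde} gives
$$\omega_s+\tfrac12\omega_{xx}+\gamma u_x\omega_x+3\gamma u_{xx}\omega=0.$$
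Start \eqref{sde} at $x>0$ at time $s$, and let $\vartheta$ be the hitting time of $0$. By It\^o's formula,
\begin{equation}
\omega(s,x)=\E\Big[\omega(t,X_t)\,e^{3\int_s^t\gamma u_{xx}(r,X_r)dr};\ \vartheta>t\Big]
\label{fk}
\end{equation}
for $s<t<1$, and for $t=1$ if $T>0$. If $T>0$, then $\omega(1,\cdot)\geq0$ on $[0,\infty)$, because $\tanh$ is concave there. Thus $u_x(s,\cdot)$ is concave on $[0,\infty)$ for all $s$. This passes to $T=0$ by \eqref{lip}, using the functions $\min(\gamma,1/T)$, since derivatives of convex functions converge with the functions.

The continuous function $\omega(\frac12,\cdot)\geq0$ does not vanish identically on $(0,\infty)$. Otherwise $u_x(\frac12,\cdot)$ would be linear and bounded, hence zero, whereas $u(\frac12,x)\geq|x|$. The drift in \eqref{sde} is bounded up to time $\frac12$. By Girsanov's theorem, the diffusion killed at $0$ reaches every open subinterval of $(0,\infty)$ at that time with positive probability. So \eqref{fk} gives $\omega(0,x)>0$ for $x>0$.

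It follows that $u_x(0,x)/x$ is strictly decreasing, which is the first claim. The second holds because $f(T,\sqrt y)$ is an attained minimum of strictly concave functions.
\end{proof}

At zero temperature, part of the mass of $\gamma(s)ds$ may escape to $s=1$ along a sequence. The next lemma, in the spirit of \cite{ACground}, shows that this has no effect.
\begin{lem}
Suppose that either $T_n=T>0$ for all $n$, or $T_n\to T=0$. Let $\gamma_n\in\U_{T_n}$ satisfy $\int\gamma_n\leq2$ and converge almost everywhere to $\gamma\in\U_T$. Then $\Par_{T_n,h}(\gamma_n)\to\Par_{T,h}(\gamma)$ uniformly in $h$.
\label{cont}
\end{lem}
\begin{proof}
For $T>0$ this is \eqref{lip}. Let $T=0$ and $t<1$, and put
$$V_\gamma^t(h)=\sup_a\E\Big[\Big|h+W_t+\int_0^t\gamma a\Big|-\frac12\int_0^t\gamma a^2\Big].$$
We have
$$0\leq u_{T_n,\gamma_n}(0,h)-V^t_{\gamma_n}(h)-\frac12\int_t^1\gamma_n\leq\sqrt{1-t}+T_n\log2.$$
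For the lower bound, take $a$ on $[t,1]$ in \eqref{control} to be the sign of the position at time $t$. For the upper bound, use the triangle inequality and $|a|-a^2/2\leq1/2$. The same bounds hold for $(0,\gamma)$.

Since $(1-s)\gamma_n(s)\leq2$, we have $\gamma_n\to\gamma$ in $L^1[0,t]$, so $V^t_{\gamma_n}\to V^t_\gamma$ uniformly. Letting $t\to1$ shows that $u_{T_n,\gamma_n}(0,h)-\frac12\int\gamma_n$ converges uniformly to $u_{0,\gamma}(0,h)-\frac12\int\gamma$. The remaining term of the functional is $\frac12\int(1-s)\gamma_n$, which converges by dominated convergence.
\end{proof}

\subsection{The Instability at the Root}
\begin{prop}[Susceptibility]
Let $T\geq0$, $u=u_{T,\gamma_{T,0}}$ and $\chi=1/\max(1,T)$. Then $u_{xx}(0,0)=\chi$ and
$$\lim_{h\to0}\frac{f(T,h)-f(T,0)}{h^2}=\frac\chi2.$$
\label{susc}
\end{prop}
\begin{proof}
If $T\geq1$, then $u(0,x)=T\log2\cosh(x/T)+1/(2T)$, so $u_{xx}(0,0)=1/T$. Let $T<1$ and $X_0=0$. As $s\to0$ we have $X_s=W_s+O(s)$ and $u_x(s,X_s)=X_s\int_0^1u_{xx}(s,rX_s)dr$. Therefore $s^{-1}\E u_x(s,X_s)^2\to u_{xx}(0,0)^2$. This ratio equals $1$ for small $s$ by Theorem \ref{known}(b) and (d). So $u_{xx}(0,0)=1$.

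Using $\gamma_{T,0}$ as a trial function gives $f(T,h)-f(T,0)\leq u(0,h)-u(0,0)$. This yields the upper bound on the limit.

For the lower bound, let $h_n\downarrow0$. Put $T_n=T$ if $T>0$ and $T_n=h_n^3$ if $T=0$, so that $|f(T_n,\cdot)-f(T,\cdot)|\leq h_n^3$. Let $\gamma_n=\gamma_{T_n,h_n}$. By Theorem \ref{known}(c) and Helly's theorem, we may assume that $\gamma_n$ converges almost everywhere to some $\gamma\in\U_T$. Lemma \ref{cont} gives $\Par_{T,0}(\gamma)=f(T,0)$, so $\gamma=\gamma_{T,0}$. Fix $x>0$. For $h_n\leq x$, Proposition \ref{concave} gives
$$\frac{f(T_n,h_n)-f(T_n,0)}{h_n^2}\geq\frac{\Par_{T_n,h_n}(\gamma_n)-\Par_{T_n,0}(\gamma_n)}{h_n^2}\geq\frac{\Par_{T_n,x}(\gamma_n)-\Par_{T_n,0}(\gamma_n)}{x^2}.$$
The right side tends to $(u(0,x)-u(0,0))/x^2$ by Lemma \ref{cont}. Now let $x\to0$.
\end{proof}

\begin{thm}[The Toulouse Line]
For $\lambda>0$ and $T\geq0$, the maximum in \eqref{chen} is attained at a unique point $m_*(\lambda,T)$. This point is continuous in $(\lambda,T)$, and
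$$m_*(\lambda,T)>0\iff\lambda>\max(1,T).$$
In the biased SK model, $\E\big\langle(N^{-1}\sum_i\sigma_i)^2\big\rangle\to m_*^2$, where $\langle\cdot\rangle$ is the Gibbs average, or the ground state average if $T=0$.
\label{toulouse}
\end{thm}
\begin{proof}
The function $G(m)=f(T,\lambda m)-\lambda m^2/2$ decreases for $m>1$. It is strictly concave in $m^2$ by Proposition \ref{concave}. Its slope in $m^2$ at $0$ is $\lambda(\lambda\chi-1)/2$ by Proposition \ref{susc}. This proves uniqueness and the criterion for positivity. Continuity follows from uniqueness and the joint continuity of $f$.

The maximizer $h=\lambda m_*$ in $f_*=\max_{h\geq0}\{f(T,h)-h^2/2\lambda\}$ is unique, so $\partial_\lambda f_*=m_*^2/2$. The free energy per spin at finite $N$ is convex in $\lambda$, with derivative $\frac12\E\langle(N^{-1}\sum_i\sigma_i)^2\rangle-\frac1{2N}$. These derivatives converge to $\partial_\lambda f_*$.
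\end{proof}

A gauge transformation turns \eqref{ham} into the model in which a vector $\sigma^*\in\{\pm1\}^N$ is observed through $\frac\lambda N\sigma_i^*\sigma_j^*+N^{-1/2}g_{ij}$. The ground state becomes the maximum likelihood estimator. Its squared overlap with $\sigma^*$ therefore has a positive limiting mean exactly when $\lambda>1$.

For the lattice we need a stronger fact: the optimal cascade can be frozen without changing the maximizers.
\begin{cor}[One Cascade for All Magnetizations]
Let $\gamma_*=\gamma_{T,\lambda m_*}$. The function
$$U(m)=\Par_{T,\lambda m}(\gamma_*)-\lambda m^2/2$$
has maximum $f_*$, attained only at $m=\pm m_*$.
\label{frozen}
\end{cor}
\begin{proof}
The function $U$ is even, smooth, and strictly concave in $m^2$. Also $U\geq G$, with equality at $m_*$. If $m_*=0$, the slope of $U$ in $m^2$ at $0$ is $\lambda(\lambda\chi-1)/2\leq0$, and we are done. Suppose $m_*>0$. Since $G$ is the sum of a convex and a smooth function, it is differentiable at its maximum, with derivative $0$. As $U-G$ is minimal there, $U'(m_*)=0$.
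\end{proof}

\section{The Spread-Out Model}
\label{sec:model}

\subsection{The Spontaneous Magnetization}
Fix $D\geq2$ and a nonzero function $\kappa:\R^D\to[0,\infty)$ that is Lipschitz, even, positive definite and supported in $[-1,1]^D$. An example is $\kappa(x)=\prod_a(1-|x_a|)^+$. Note that $\kappa(0)>0$. For an integer $R\geq1$ and $i,j\in\Z^D$, set
$$S_{ij}=\frac{\kappa((i-j)/R)}{\sum_{z\in\Z^D}\kappa(z/R)}.$$
Given a finite cube $\Lambda$, fix $\sigma_j=+1$ outside $\Lambda$ and restrict the sum in \eqref{ham} to pairs that meet $\Lambda$. We write $\langle\cdot\rangle$ for the Gibbs average, defined at $T=0$ as the limit $T\downarrow0$. Distances are taken in the $\ell^\infty$ norm, and $\av$ denotes a uniform average.

\begin{df}
The lower and upper spontaneous magnetizations $m_R^-(\lambda,T)$ and $m_R^+(\lambda,T)$ are the lower and upper limits of $\E\langle\av_{i\in\Lambda}\sigma_i\rangle$ along the cubes $\Lambda=[0,n!)^D$.
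\end{df}
The factorial only ensures that $\Lambda$ can be tiled by the blocks used below.

\begin{thm}[The Ferromagnetic Phase on the Lattice]
\leavevmode
\begin{enumerate}[(i)]
\item If $\lambda\leq1$, then $m_R^\pm(\lambda,T)=0$ for all $R$ and all $T\geq0$.
\item As $R\to\infty$, $m_R^\pm\to m_*$ uniformly on compact subsets of $(0,\infty)\times[0,\infty)$.
\end{enumerate}
In particular, for every compact subset of $\{(\lambda,T):T\geq0,\ \lambda>\max(1,T)\}$ there is $R_0$ such that $m_R^->0$ on that subset for all $R\geq R_0$.
\label{main}
\end{thm}

Part (i) is a combination of two known inequalities, and we dispose of it first.
\begin{proof}[Proof of Theorem \ref{main}(i)]
We follow Nishimori \cite{Nishimori}. Let $\sigma^*_i$ be independent uniform signs and $Y_{ij}=\sigma_i^*\sigma_j^*J_{ij}$. Then $\sigma_i^*\langle\sigma_i\rangle$ is the magnetization at $i$ for the couplings $Y$ and the boundary condition $\sigma^*_{\Lambda^c}$. It is thus a function of $(Y,\sigma^*_{\Lambda^c})$ bounded by $1$, and
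$$(\E\langle\sigma_i\rangle)^2\leq\E\big[\E[\sigma_i^*\,|\,Y,\sigma^*_{\Lambda^c}]^2\big].$$
The information-percolation bound \cite{AB,PW} states that the right side is at most the probability that $i$ is connected to $\Lambda^c$ in the independent bond percolation with $p_{jj'}=\E\big[\E[\sigma_j^*\sigma_{j'}^*|Y_{jj'}]^2\big]$. With $a=\lambda^2S_{jj'}$ and $z$ standard gaussian,
$$p_{jj'}=\E\tanh(a+\sqrt a z)\leq a.$$
So $\sum_{j'\neq j}p_{jj'}\leq1-S_{00}<1$. Counting paths gives $(\E\langle\sigma_i\rangle)^2\leq(1-S_{00})^{\operatorname{dist}(i,\Lambda^c)/R}$.
\end{proof}

\subsection{Coarse Graining}
From now on, $(\lambda,T)$ lies in a fixed rectangle $\K=[\lambda_1,\lambda_2]\times[0,T_0]$ with $\lambda_1>0$. Let $K\geq4$ be large and $\eps>0$ small, and take $R$ large in terms of both. Tile $\Z^D$ by {\it cells} of side $\ell=\lfloor\eps R\rfloor$. Group the cells into {\it blocks} of side $\lceil K/\eps\rceil\ell$, which lies between $KR/2$ and $2KR$. We assume that $\Lambda$ is a union of blocks. Two blocks are {\it adjacent} if they touch, possibly at a corner. Sites in distinct non-adjacent blocks do not interact.

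The letter $C$ denotes constants that depend only on $D$, $\kappa$ and $\K$. The letter $c$ denotes positive constants that may also depend on $K$, $\eps$ and the tolerances $\theta,\delta$ introduced below. They never depend on $R$, $\Lambda$ or the point $(\lambda,T)\in\K$. A quantity is {\it exponentially small} if it is at most $e^{-cR^D}$.

For cells $B,B'$ put
$$P(B,B')=\ell^{-D}\sum_{i\in B,j\in B'}S_{ij},\qquad m_B=\av_{i\in B}\sigma_i,\qquad M_B=\sum_{B'}P(B,B')m_{B'}.$$
The matrix $P$ is symmetric, stochastic and positive semi-definite. Let $B(i)$ be the cell of $i$, and let $|B-B'|$ be the distance between the centers of two cells divided by $R$. Since $\kappa$ is Lipschitz and $\kappa(0)>0$, there are $L,p>0$ and $\rho\in(0,1)$, depending only on $D$ and $\kappa$, such that for small $\eps$
\begin{gather}
\sum_j\big|S_{ij}-\ell^{-D}P(B(i),B(j))\big|\leq C\eps,\qquad P(B,B')\leq C\eps^D,\label{cell}\\
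\sum_{B''}|P(B,B'')-P(B',B'')|\leq L|B-B'|,\label{smooth}\\
P(B,B')\geq p\,\eps^D\quad\text{if }|B-B'|\leq2\rho.\label{lower}
\end{gather}

For a block $Q$, let $S^Q$ and $P^Q$ be the restrictions of $S$ and $P$ to $Q$, and put $M^Q=P^Qm$. Both matrices lie between $0$ and the identity as quadratic forms. Only a fraction $C/K$ of $Q$ interacts with the outside. Hence
\begin{equation}
\av_{B\subset Q}|M_B-M_B^Q|\leq C/K,\qquad\big|\av_{B\subset Q}M_B-\av_{i\in Q}\sigma_i\big|\leq C/K.
\label{surface}
\end{equation}

\section{Local Estimates}
\label{sec:local}

\subsection{Blocks}
We first show that the local magnetization in a block is mostly close to $\pm m_*$.
\begin{df}
A block $Q\subset\Lambda$ is $\theta$-atypical if $\av_{B\subset Q}\big||M_B^Q|-m_*\big|>\theta$.
\end{df}
This event depends only on the spins in $Q$.

\begin{prop}[Atypical Blocks]
Let $\theta>0$. There are $K_0$ and $\eps_0$ such that the following holds for $K\geq K_0$, $\eps\leq\eps_0$ and large $R$. For $(\lambda,T)\in\K$ with $T>0$, any $n$ pairwise non-adjacent blocks of $\Lambda$ are all $\theta$-atypical with $\E\langle\cdot\rangle$-probability at most $e^{-cR^Dn}$.
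\label{blocks}
\end{prop}
\begin{proof}
In the first two steps we fix one point of $\K$, where $T=0$ is allowed. Let $N=|Q|$, and let $H_Q$ be the part of $H$ inside $Q$. Let $A$ be the set of $(\theta/2)$-atypical configurations. By Corollary \ref{frozen}, there is $b>0$, depending only on $\theta$ and the point, such that
$$\av_{B\subset Q}U(M_B^Q)\leq f_*-6b\quad\text{on }A.$$

{\it Step 1: upper bound.} Fix a profile $(m_B)_{B\subset Q}$ that occurs in $A$, and write $M_i=M^Q_{B(i)}$. Since $P^Q\geq(P^Q)^2$, estimate \eqref{cell} shows that every $\sigma$ with this profile satisfies
\begin{align*}
\sigma^\top S^Q\sigma&\leq\ell^Dm^\top P^Qm+C\eps N=2\sum_iM_i\sigma_i-\ell^Dm^\top P^Qm+C\eps N\\
&\leq2\sum_iM_i\sigma_i-\sum_iM_i^2+C\eps N.
\end{align*}
Insert this in $H_Q$ and then drop the constraint on the profile. Proposition \ref{ass}, with $h_i=\lambda M_i$ and $\gamma=\gamma_*$, bounds the expected free energy of the profile by
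$$\sum_iU(M_i)+C\eps N\leq N(f_*-5b)$$
for small $\eps$. The number of profiles is polynomial in $R$, and each free energy is $\sqrt N$-Lipschitz in $g$. By \eqref{conc}, outside an event of exponentially small probability,
\begin{equation}
F_T(H_Q;A)\leq N(f_*-4b).
\label{up}
\end{equation}

{\it Step 2: lower bound.} Put $e=K^{-1}+\eps$. From $(\sigma-m_*\mathbf 1)^\top S^Q(\sigma-m_*\mathbf 1)\geq0$ we get
$$\lambda\sum_{i<j}S^Q_{ij}\sigma_i\sigma_j\geq\lambda m_*\sum_i\sigma_i-\frac{\lambda m_*^2}2N-CeN.$$
We compare the random part of $H_Q$ with independent SK models on the cells. After adding gaussian constants, the two covariances are $\frac12\tau^\top S^Q\tau$ and $\frac12\ell^D\sum_B(\av_B\tau)^2$. By \eqref{cell} and $P^Q\leq I$, the first minus the second is at most $C\eps N$. On the diagonal, this difference is at least $-CN/K$.

Apply \eqref{interp} at the temperature $T'=\max(T,\sqrt e)$. The comparison costs at most $CeN/T'$, and the change from $T$ to $T'$ costs at most $C\sqrt eN$. Since $\ell\to\infty$,
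$$\E F_T(H_Q)\geq N\Big(f(T,\lambda m_*)-\frac{\lambda m_*^2}2-C\sqrt e-o(1)\Big).$$
For large $K$ and small $\eps$, it follows from \eqref{conc} that, outside an event of exponentially small probability,
\begin{equation}
F_T(H_Q)\geq N(f_*-b).
\label{down}
\end{equation}

{\it Step 3: boundary conditions.} Let $H_\partial$ be the interaction between $Q$ and its complement. It involves at most $CN/K$ spins. Its mean and its variance are at most $CN/K$ in absolute value. A union bound over these spins shows that, for large $K$ and outside an event of exponentially small probability,
\begin{equation}
\max_\sigma|H_\partial(\sigma)|\leq bN/2\quad\text{for all }\lambda\leq\lambda_2.
\label{bdry}
\end{equation}

The free energies in \eqref{up} and \eqref{down} are $N$-Lipschitz in $\lambda$ and in $T$. Take a neighborhood of our point in which they change by at most $bN/2$ and $m_*$ changes by at most $\theta/2$. In this neighborhood, every $\theta$-atypical configuration belongs to $A$. Suppose that \eqref{up}, \eqref{down} and \eqref{bdry} hold. Then, given any configuration outside $Q$, the conditional Gibbs probability that $Q$ is $\theta$-atypical is at most $e^{-bN/T}\leq e^{-bN/T_0}$.

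For non-adjacent blocks, these three events depend on disjoint sets of couplings. Conditioning on one block at a time therefore gives the stated bound in the neighborhood. Finitely many such neighborhoods cover $\K$.
\end{proof}

\subsection{The Response of a Cell}
Proposition \ref{blocks} does not exclude a thin unmagnetized layer between regions of opposite sign. To rule this out, we show that every cell follows its local field. The proof does not condition on the surrounding spins, which could be chosen to defeat the field. It uses the gauge symmetry instead. Put
$$c_0=\inf_{0<T\leq T_0,\ |h|\leq2\lambda_2}\ \frac{d}{dh}\E\tanh\frac{h+z}T,\qquad c_1=\frac{c_0}4,$$
with $z$ standard gaussian. The derivative equals $(2\pi)^{-1/2}\int\cosh^{-2}(v)e^{-(Tv-h)^2/2}dv$, so $0<c_0<1$.

\begin{df}
A cell $B\subset\Lambda$ is $\delta$-sluggish if $|M_B|\geq\delta$ and $m_B\sgn M_B<c_1|M_B|$.
\end{df}

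\begin{prop}[Sluggish Cells]
Let $\delta>0$, let $\eps$ be small in terms of $\delta$, and let $R$ be large. For $(\lambda,T)\in\K$ with $\lambda\geq1$ and $T>0$, any $n$ cells lying in distinct, pairwise non-adjacent blocks of $\Lambda$ are all $\delta$-sluggish with $\E\langle\cdot\rangle$-probability at most $e^{-cR^Dn}$.
\label{response}
\end{prop}
\begin{proof}
Let $E$ be the union of the $n$ cells. For each of them, $M_B'=M_B-P(B,B)m_B$ depends only on the spins outside $E$, and it differs from $M_B$ by at most $C\eps$. Partition the configurations into at most $(C/\eps)^n$ classes
$$\Omega_b=\{M_B'\in[b_B,b_B+\eps)\text{ for all }B\subset E\},\qquad b_B\in\eps\Z.$$
It suffices to treat one nonempty class with $\delta/2\leq|b_B|\leq2$ for all $B\subset E$.

Let $H^0$ be $H$ without the terms $\lambda S_{ij}\sigma_i\sigma_j$ that involve a site of $E$. Put $h_i=\lambda b_{B(i)}$ for $i\in E$, and
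$$Y(t)=F_T\Big(H^0+t\sum_{i\in E}h_i\sigma_i;\ \Omega_b\Big).$$
By \eqref{cell}, $|H-H^0-\sum_Eh_i\sigma_i|\leq C\eps|E|$ on $\Omega_b$. A sluggish cell satisfies $b_Bm_B\leq c_1b_B^2+C\eps$. Let $A$ be the part of $\Omega_b$ where all $n$ cells are sluggish. Then
\begin{equation}
F_T(H;A)-F_T(H)\leq Y(0)-Y(1)+\lambda c_1\sum_{i\in E}b_{B(i)}^2+C\eps|E|.
\label{ratio}
\end{equation}

We have $Y'(t)=\sum_Eh_i\langle\sigma_i\rangle_t$, where $\langle\cdot\rangle_t$ is the Gibbs average that corresponds to $Y(t)$. Fix $i\in E$. Let $Z_\pm$ be the partition functions on $\Omega_b\cap\{\sigma_i=\pm1\}$, without the term $th_i\sigma_i$. Then
$$\langle\sigma_i\rangle_t=\tanh\frac{th_i+\Phi}T,\qquad\Phi=\frac T2\log\frac{Z_+}{Z_-}.$$
Regard $\Phi$ as a function of $(g_{ij})_j$, all other couplings being fixed. It is odd, because $\Omega_b$ does not constrain $\sigma_i$ and $H^0$ has no bias term at $i$. It is $1$-Lipschitz, because $|\partial\Phi/\partial g_{ij}|\leq\sqrt{S_{ij}}$. By \eqref{iso}, $|\Phi|$ is stochastically smaller than $|z|$. For $h\geq0$, the function
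$$\frac12\Big(\tanh\frac{h+y}T+\tanh\frac{h-y}T\Big)=\frac{\sinh(2h/T)}{\cosh(2h/T)+\cosh(2y/T)}$$
is nonincreasing in $|y|$. Let $\E'$ denote the expectation over the couplings that involve a site of $E$. We conclude that
$$h_i\,\E'\langle\sigma_i\rangle_t\geq|h_i|\,\E\tanh\frac{t|h_i|+z}T\geq c_0th_i^2.$$

Integrating in $t$ gives $\E'[Y(1)-Y(0)]\geq\frac12c_0\lambda^2\sum_Eb_{B(i)}^2$. Since $\lambda\geq1$, the $\E'$-expectation of the right side of \eqref{ratio} is at most $-(c_0\delta^2/16-C\eps)|E|$. This is at most $-c_0\delta^2|E|/32$ for small $\eps$. As a function of the couplings averaged by $\E'$, $Y(1)-Y(0)$ is $2\sqrt{|E|}$-Lipschitz. By \eqref{conc}, $\langle\mathbf 1_A\rangle\leq e^{-c|E|}$ outside an event of probability $e^{-c|E|}$. Finally, $|E|=n\ell^D$.
\end{proof}

\section{Contours}
\label{sec:contours}

\subsection{The Sign of a Block}
We measure the disagreement between a block $Q\subset\Lambda$ and its surroundings by
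$$\G(Q)=\eps^D\sum_{B\subset Q}\sum_{B'}P(B,B')\,(m_Bm_{B'})^-,$$
where $x^-=\max(-x,0)$, and $B'$ runs over all cells of $\Z^D$. The next lemma is deterministic.

\begin{lem}
Given $a_0\in(0,1]$ and $K$, there are $\delta,w>0$ such that the following holds for small $\eps$ and large $R$. Suppose that a block $Q\subset\Lambda$ contains no $\delta$-sluggish cell, that $|M_{B_*}|\geq a_0$ for some $B_*\subset Q$, and that $\G(Q)<w$. Then:
\begin{enumerate}[(a)]
\item all $M_B$ and $m_B$ with $B\subset Q$ have the same sign, and $|m_B|\geq c_1\delta$;
\item no adjacent block has $m_B$ of the opposite sign, with $|m_B|\geq c_1\delta$, on all of its cells.
\end{enumerate}
\label{sign}
\end{lem}
\begin{proof}
We may assume that $M_{B_*}\geq a_0$. Write $M=M^+-M^-$, where $M^\pm$ is obtained by applying $P$ to the positive or negative part of $m$. By \eqref{smooth}, $M$ and $M^\pm$ are $L$-Lipschitz. Define
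$$r(a)=\min\Big(\rho,\frac a{4L}\Big),\qquad a_{n+1}=\min\Big(a_n,\ \frac{pc_1}8\,a_n\,r(a_n)^D\Big).$$
Let $\bar n=\lceil4K/\rho\rceil$ and $\delta=a_{\bar n}/4$. Choose
$$0<w<\min\Big\{\frac3{16}c_1a_{\bar n}^2\,r(a_{\bar n})^D,\ \ p\,(\rho/2)^{2D}c_1^2\delta^2\Big\}.$$

For $r\leq1$, any cell of $Q$ has at least $(r/\eps)^D$ cells of $Q$ within distance $r$. Since no cell is sluggish, we obtain the following for $a_{\bar n}\leq a\leq1$:
\begin{equation}
\begin{gathered}
\text{if $B_0\subset Q$ and $M_{B_0}\geq a/2$, then $m_B\geq c_1a/4$}\\
\text{for all $B\subset Q$ with $|B-B_0|\leq r(a)$.}
\end{gathered}
\label{ball}
\end{equation}

Let $Q_n$ be the set of cells of $Q$ within distance $n\rho/2$ of $B_*$. We show by induction that $M\geq a_n$ on $Q_n$ for $n\leq\bar n$. The case $n=0$ is the hypothesis. Assume the claim for some $n<\bar n$, and put $a=a_{n+1}$. Each cell of $Q_{n+1}$ is within $\rho$ of a cell of $Q_n$. By \eqref{ball} and \eqref{lower},
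$$M^+\geq p\,r(a_n)^Dc_1a_n/4\geq2a\quad\text{on }Q_{n+1}.$$

Suppose that $M<a$ somewhere on $Q_{n+1}$. This set is a box that contains $B_*$, and $M$ changes by at most $L\eps\leq a/2$ between neighboring cells. So some $B_0\in Q_{n+1}$ has $a/2\leq M_{B_0}<a$. There $M^-_{B_0}\geq a$. All cells $B\subset Q$ within $r(a)$ of $B_0$ then have $m_B\geq c_1a/4$ and $M_B^-\geq3a/4$. Hence $\G(Q)\geq\frac3{16}c_1a^2r(a)^D>w$, a contradiction. This completes the induction.

Since $Q_{\bar n}$ contains all cells of $Q$, we have $M\geq4\delta$ on $Q$. As no cell is sluggish, (a) follows.

If (b) failed, take two touching cells, one in each block. In each block, take the cells within $\rho/2$ of the chosen one. By \eqref{lower}, these pairs contribute at least $p(\rho/2)^{2D}c_1^2\delta^2>w$ to $\G(Q)$.
\end{proof}

\subsection{Order at Finite Range}
\begin{proof}[Proof of Theorem \ref{main}(ii)]
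Fix $\theta\in(0,1/4)$. We choose the parameters in the following order.
\begin{enumerate}[1.]
\item Take $K$ as in Proposition \ref{blocks}, and so large that the bounds in \eqref{surface} are at most $\theta$.
\item Take $\delta$ and $w$ from Lemma \ref{sign} with $a_0=2\theta$.
\item Take $\eps$ small enough for Propositions \ref{blocks} and \ref{response} and Lemma \ref{sign}, and so that $\eps K^D$ is small compared with $w$.
\item Take $R$ large.
\end{enumerate}
We show that, for every $(\lambda,T)\in\K$ with $T>0$, every $\Lambda$ and every block $Q_0\subset\Lambda$,
\begin{equation}
\big|\av_{i\in Q_0}\sigma_i-m_*\big|\leq11\theta
\label{goal}
\end{equation}
outside an event of exponentially small $\E\langle\cdot\rangle$-probability. Averaging over $Q_0$ then gives $|\E\langle\av_\Lambda\sigma_i\rangle-m_*|\leq12\theta$ for large $R$. This extends to $T=0$ at fixed $\Lambda$ by the continuity of $m_*$, and the theorem follows.

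If $m_*\leq4\theta$, then \eqref{goal} follows from Proposition \ref{blocks} and \eqref{surface}. Assume that $m_*>4\theta$. Then $\lambda>1$ by Theorem \ref{toulouse}.

{\it Step 1: bad components.} Call a block $Q\subset\Lambda$ {\it bad} if it is $\theta$-atypical, or contains a $\delta$-sluggish cell, or has $\G(Q)\geq w$. Call all other blocks {\it good}, including those outside $\Lambda$. By \eqref{surface}, a good block of $\Lambda$ contains a cell with $|M_B|\geq m_*-2\theta\geq a_0$. By Lemma \ref{sign}, it has a well-defined sign. The blocks outside $\Lambda$ have sign $+$. Adjacent good blocks have the same sign. If $Q_0$ is good and positive, then \eqref{surface} gives \eqref{goal} with $3\theta$ on the right side.

Suppose that $Q_0$ is not good and positive. We claim that some connected component $\Gamma$ of the bad blocks, of size $n$ say, contains a block within $n$ steps of $Q_0$. This is clear if $Q_0$ is bad. Otherwise, consider the cluster of good negative blocks that contains $Q_0$. It is finite, and all blocks adjacent to it are bad. Those in the infinite component of its complement form a connected set by Appendix \ref{app:boundary}. This set meets both half-lines from $Q_0$ along the first axis, which proves the claim.

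There are at most $C^n$ such sets $\Gamma$ of size $n$. It remains to show that a given $\Gamma$ is a component of the bad blocks with probability at most $e^{-cR^Dn}$. One of the three defects occurs in at least $n/3$ of its blocks. For the first two defects, we can select at least $n/(3\cdot2^D)$ of these blocks that are pairwise non-adjacent. Propositions \ref{blocks} and \ref{response} then give the bound, since the number of choices of blocks and cells is at most $e^{n/c}$. We are left with the case
\begin{equation}
\sum_{Q\in\Gamma}\G(Q)\geq nw/3.
\label{third}
\end{equation}

{\it Step 2: the flip.} Consider a connected component of the complement of $\Gamma$. Its blocks adjacent to $\Gamma$ are good. They form a connected set by Appendix \ref{app:boundary}, so they share one sign. Define $s_B$ to be this sign for all cells $B$ of the component. For cells in $\Gamma$, put $s_B=\sgn m_B$, with $\sgn0=+1$. Multiply $s$ by a global sign so that $s=+1$ outside $\Lambda$, and set $s_i=s_{B(i)}$. For given $\Gamma$, there are at most $e^{n/c}$ possible functions $s$.

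Let $B,B'$ be cells with $P(B,B')>0$. If neither lies in $\Gamma$, they belong to the same component and $s_Bs_{B'}=1$. Otherwise each of them lies in $\Gamma$ or in an adjacent good block, so that $s_Bs_{B'}=\sgn m_B\sgn m_{B'}$. Let $V$ be the bias part of $H$, that is, the sum of the terms $\lambda S_{ij}\sigma_i\sigma_j$. By \eqref{cell} and \eqref{third},
$$V(s\sigma)-V(\sigma)\geq\lambda\ell^D\eps^{-D}\sum_{Q\in\Gamma}\G(Q)-C\eps K^DR^Dn\geq\frac w8R^Dn=:\Delta.$$
Here we used $\ell^D\eps^{-D}\geq R^D/2$ for large $R$, and the choice of $\eps$.

{\it Step 3: flipping the disorder.} Fix one of the functions $s$, and let $A_s=\{\sigma:V(s\sigma)-V(\sigma)\geq\Delta\}$. Let $H^s$ be the Hamiltonian with $g_{ij}$ replaced by $s_is_jg_{ij}$ and with the same bias. The map $\sigma\mapsto s\sigma$ preserves the boundary condition, and $H(\sigma)\leq H^s(s\sigma)-\Delta$ on $A_s$. Therefore
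$$\langle\mathbf 1_{A_s}\rangle\leq\exp\frac{F_T(H^s)-F_T(H)-\Delta}T.$$

Condition on the couplings with $s_is_j=1$. The difference $F_T(H^s)-F_T(H)$ is an odd function of the remaining couplings, so its conditional mean is zero. Each of these couplings involves a site of $\Gamma$, so its Lipschitz constant is at most $2(n(2KR)^D)^{1/2}$. By \eqref{conc}, the difference exceeds $\Delta/2$ with probability at most $e^{-cR^Dn}$. Thus
$$\E\langle\mathbf 1_{A_s}\rangle\leq e^{-\Delta/2T_0}+e^{-cR^Dn}.$$
For large $R$, we can sum over $s$, $\Gamma$ and $n$. This proves \eqref{goal}.
\end{proof}

\appendix
\section{Gaussian Inequalities}
Let $V_0$ and $V_1$ be independent centered gaussian processes on a countable set with summable reference weights. Suppose that their covariances are bounded, with difference $\mathcal C=\operatorname{Cov}V_1-\operatorname{Cov}V_0$. Let $\varphi(t)$ be the expected free energy of $\sqrt tV_1+\sqrt{1-t}V_0$ at temperature $T>0$. Integration by parts gives
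\begin{equation}
\varphi'(t)=\frac1{2T}\E\big\langle\mathcal C(\sigma^1,\sigma^1)-\mathcal C(\sigma^1,\sigma^2)\big\rangle_t,
\label{interp}
\end{equation}
where $\sigma^1$ and $\sigma^2$ are independent samples from the Gibbs measure.

If $\Phi$ is an $a$-Lipschitz function of a standard gaussian vector, then
\begin{equation}
\mathbb P(|\Phi-\E\Phi|\geq t)\leq2e^{-t^2/2a^2}.
\label{conc}
\end{equation}
If $\Phi$ is odd and $1$-Lipschitz, then $\mathbb P(\Phi\leq0)\geq1/2$. The gaussian isoperimetric inequality \cite{Ledoux} gives $\mathbb P(\Phi\leq t)\geq\mathbb P(z\leq t)$ for $t\geq0$. By symmetry,
\begin{equation}
\mathbb P(|\Phi|\leq t)\geq\mathbb P(|z|\leq t).
\label{iso}
\end{equation}

\section{Boundaries in $\Z^D$}
\label{app:boundary}
Join two points of $\Z^D$ when their $\ell^\infty$ distance is $1$. Let $\Gamma$ be a finite connected set, and let $A$ be a connected component of its complement. Then the points of $A$ adjacent to $\Gamma$ form a connected set. This is Tim\'ar's boundary lemma \cite{Timar}, applied to a graph whose cycle space is generated by triangles.

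\end{document}
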